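\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{mathtools,amsthm,amssymb,cite,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\vw}{\mathsf{v}}
\newcommand{\CIE}{C_{\mathrm{S-IE}}}
\newcommand{\CCF}{C_{\mathrm{S-CF}}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Benefit of a Cooperation Facilitator Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Noorzad, Effros, Langberg, and Ho showed that a low-rate link from a
cooperation facilitator to the encoders of a multiple access channel can
raise the sum-capacity by far more than the rate of the link. The capacity
of their model has remained unknown. We prove that it cannot be computed,
even to within a fixed percentage. From any Turing machine we construct a
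deterministic two-user channel and a cooperation rate logarithmic in its
capacity. If the machine halts, cooperation doubles the sum-capacity, up to
a logarithmic term. If it does not, the sum-capacity grows by a factor of
at most $2-c$, where $c>0$ is an absolute constant. Thus, unlike the
channels with independent or conferencing encoders, this model has no
computable capacity formula. The capacity of the multiple access diamond
channel is also uncomputable.
\end{abstract}

\section{Introduction}

The multiple access channel is the best understood channel of network
information theory. Its capacity region has a single-letter description
\cite{Ahlswede,Liao}, and it keeps one when the encoders may confer over
links of finite capacity \cite{Willems}. In both cases the value of any
amount of cooperation can be read off from a finite optimization problem.

Noorzad, Effros, Langberg, and Ho \cite{NELH} introduced a different kind of
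cooperation. A \emph{cooperation facilitator} (CF) sees both messages and
sends a common description of rate $\delta$ to the two encoders. They found
channels for which the resulting gain in sum-capacity is almost exponential
in $\delta$. This raises two questions. What is the capacity of the model?
And for which channels does a little cooperation help a lot?

We show that no algorithm answers either question. It is undecidable whether
a logarithmic cooperation rate essentially doubles the sum-capacity of a
given deterministic channel, or falls short of doubling it by a fixed
percentage. The percentage does not depend on the instance. Hence every
computable formula for the CF model, and every enumerable family of outer
bounds, misses the sum-capacity of some channel by a constant factor.

The construction starts from the channel of \cite{NELH}, which erases its
input unless the two input symbols index a ``good'' entry of a random
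matrix. The CF pays to steer the encoders to a good entry. We let the
receiver see only half of each symbol. A good entry can then be sent twice,
showing a different half each time, while the CF pays once. Our main
technical result says that such exact repetition is the \emph{only} way to
spend the cooperation rate efficiently. An efficient code therefore contains
a matching of time slots. We arrange for this matching to encode a finite
action of a free group that passes a prescribed local test. Whether such an
action exists is undecidable, by the recent disproof of the Aldous--Lyons
conjecture \cite{BCLV,BCV}.

Section \ref{sec:prior} reviews earlier work, and Section \ref{sec:model}
gives the model and the results.

\section{Prior Work} \label{sec:prior}

Consider a discrete memoryless multiple access channel (DM-MAC)
$(\mathcal{X}_1\times\mathcal{X}_2,p(y|x_1,x_2),\mathcal{Y})$ with finite
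alphabets. With independent encoders (IE), its sum-capacity is
\cite{Ahlswede,Liao}
\begin{equation} \label{eq:ie}
  \CIE=\max_{p(x_1)p(x_2)}I(X_1,X_2;Y).
\end{equation}
Conferencing adds at most the total capacity of the conferencing links
\cite{Willems}.

For the CF model, \cite{NELH} gives channels with a gain of order $m$ at a
cooperation rate slightly above $\log m$. Noorzad, Effros, and Langberg
\cite{NELk} give general inner and outer bounds, and show that the gain has
infinite slope at $\delta=0$ for a large class of channels. They also prove
that the sum-capacity is continuous at $\delta=0$ \cite{NELneg}. Kosut,
Effros, and Langberg \cite{KEL} study the second-order rate. The bounds of
\cite{NELk} do not meet in general. The same is true of the known bounds for
the closely related multiple access diamond channel \cite{TK,KLC,SBK}. The
inner bounds for both problems adapt Marton's broadcast scheme, which Huang,
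Liu, and Liu \cite{HLL} recently showed to be suboptimal for the broadcast
channel.

Capacity is known to be uncomputable for channels with memory \cite{EP,BSP}.
Exact solvability of network coding problems is undecidable \cite{Li}, as is
membership in the closed entropy cone \cite{Yashfe}. The last two results
are about exact feasibility, and do not rule out approximation. Our channels
are memoryless and deterministic, and the gap is a constant factor.

The only deep result we use is Theorem \ref{thm:bclv} below, due to Bowen,
Chapman, Lubotzky, and Vidick \cite{BCLV,BCV}, which builds on
$\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP}. Several other ideas are borrowed.
The random matrix, its block property, and the way the CF uses that property
come from \cite{NELH}. Our additional property of the matrix is a form of
two-source non-malleable extraction \cite{CG}. Revealing coordinates to use
up dependence goes back to Dueck's wringing method \cite{Dueck}. We locate
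repetitions with the Fourier analysis of the linearity test \cite{BCHKS}, in
the spirit of Kalai's proof of Arrow's theorem \cite{Kalai}. We amplify the
gap with random walks, as in Dinur's powering step \cite{Dinur}.

\section{The Cooperation Facilitator: Model and Result} \label{sec:model}

The messages $W_1$ and $W_2$ are independent and uniform, with rates $R_1$
and $R_2$. At blocklength $n$, the CF computes $Z=\phi_n(W_1,W_2)$, which
takes at most $\lceil 2^{n\delta}\rceil$ values. Encoder $i$ sends
$X_i^n=f_{in}(W_i,Z)$, and the decoder estimates both messages from $Y^n$.
The sum-capacity $\CCF(\delta)$ is the supremum of $R_1+R_2$ over rate pairs
achievable with vanishing average error probability. Logarithms are to base
2, and $[n]=\{1,\dots,n\}$.

\begin{thm} \label{thm:main}
There exist a constant $c\in(0,1)$ and an algorithm with the following
behavior. Given a Turing machine $\TM$, the algorithm computes integers
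$\kappa$ and $m_0$. Given also $m\geq m_0$, it outputs a deterministic DM-MAC
and integers $C_m\geq m$ and $\delta_m\in[\log m,\kappa\log m]$ such that
\begin{equation} \label{eq:mainie}
  C_m\leq \CIE\leq C_m+5\delta_m,
\end{equation}
and
\begin{align}
  \CCF(\delta_m)&\geq 2C_m && \text{if $\TM$ halts,} \label{eq:mainyes}\\
  \CCF(\delta_m)&\leq (2-c)C_m && \text{if $\TM$ does not halt.} \label{eq:mainno}
\end{align}
\end{thm}

The output alphabet has at most $2^{2C_m}+1$ symbols. So when $\TM$ halts,
a logarithmic cooperation rate is essentially as good as unlimited
cooperation.

\begin{cor} \label{cor:noformula}
Consider any algorithm that, given a deterministic DM-MAC and an integer
$\delta$, prints a finite or infinite list of rational upper bounds on
$\CCF(\delta)$. There is an input with $\CCF(\delta)>0$ on which every
printed bound is at least $(1+c/2)\CCF(\delta)$. In particular, no algorithm
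estimates $\CCF(\delta)$ to within a factor of $1+c/5$.
\end{cor}
\begin{proof}
Suppose there is no such input, and run the algorithm on the channel of
Theorem \ref{thm:main}. If $\TM$ does not halt, it eventually prints a number
below $(1+c/2)(2-c)C_m<2C_m$. If $\TM$ halts, it never does. Then the
non-halting machines could be enumerated, which is impossible. The last
claim follows from $(1+c/5)^2<1+c/2$.
\end{proof}

This rules out, for example, every formula that maximizes an expression in
entropies over a computable number of channel uses, with auxiliary alphabets
of computable size and with Markov and non-strict rate constraints. Such a
maximum can be approximated from above by refining a grid.

In the multiple access diamond channel \cite{TK}, one source reaches the two
inputs of a DM-MAC through two relays. Each relay is connected to the source
by its own noiseless link of given capacity.

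\begin{cor} \label{cor:diamond}
No algorithm approximates the capacity of the multiple access diamond
channel to within any fixed additive constant, even for deterministic MACs
and integer link capacities.
\end{cor}

We construct the channel in Section \ref{sec:channel}. We prove
(\ref{eq:mainie}) in Section \ref{sec:IE}, (\ref{eq:mainyes}) in Section
\ref{sec:inner}, and (\ref{eq:mainno}) and Corollary \ref{cor:diamond} in
Section \ref{sec:outer}. The lemmas are proved in the appendices.

\section{Channel Construction} \label{sec:channel}

The channel has two ingredients: a local test for finite group actions, and
a matrix of good entries.

\subsection{Tests and Patches}

Let $\mathbb{F}$ be a free group of finite positive rank with identity $e$.
Let $\Sigma$ consist of its generators and their inverses, and let $\Gamma_r$
be the set of elements of length at most $r$. A \emph{test} is a finite set
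$\mathcal{K}\subseteq\mathbb{F}$ together with a family $\mathcal{D}$ of
subsets of $\mathcal{K}$. When $\mathbb{F}$ acts on a set, a point $x$
\emph{passes} if $\{k\in\mathcal{K}:kx=x\}\in\mathcal{D}$.

\begin{thm}[\cite{BCLV,BCV}] \label{thm:bclv}
There is an algorithm that maps a Turing machine $\TM$ to a free group
$\mathbb{F}$, a test $(\mathcal{K},\mathcal{D})$, and a rational $\lambda>0$
with the following properties. If $\TM$ halts, then $\mathbb{F}$ has an
action on a nonempty finite set in which every point passes. If $\TM$ does
not halt, then in every action of $\mathbb{F}$ on a nonempty finite set, at
least a fraction $\lambda$ of the points fail.
\end{thm}

This is the main theorem of \cite{BCV} composed with the reduction from
tailored games to subgroup tests in \cite{BCLV}. That reduction preserves
perfect strategies, and its soundness loss is an explicit function of the
game. We have merged the challenges of the subgroup test into one by
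requiring a point to pass all of them.

Fix $\TM$, its test, and $r_0\geq1$ with $\mathcal{K}\subseteq\Gamma_{r_0}$.
Given positive integers $r$ and $J$, put $\rho=r+r_0+J$. A \emph{patch} is a
function $\nu$ on $\Gamma_\rho$, whose values we call \emph{names}, such that

(P1) $\nu(w)=\nu(w')$ implies $\nu(vw)=\nu(vw')$ whenever
$w,w',vw,vw'\in\Gamma_\rho$, and

(P2) $\{k\in\mathcal{K}:\nu(kw)=\nu(w)\}\in\mathcal{D}$ for every
$w\in\Gamma_r$.

\noindent For example, if every point of an action passes, then
$w\mapsto wx$ is a patch for each point $x$. For a function $\nu$ on a ball,
the \emph{$j$-view} at $w$ is
\begin{equation*}
  \vw_j(\nu,w)=\big(\nu(vw)\big)_{v\in\Gamma_j}.
\end{equation*}
A view at $e$ is \emph{central}. We regard each sequence $u\in\Sigma^r$ as an
element of $\Gamma_r$, but count different sequences separately.

When $\TM$ does not halt, finitely many patches cannot fit together.

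\begin{lem} \label{lem:patch}
From the test and $\lambda$ one can compute $r$ and $J$ for which the
following holds. Suppose that $\TM$ does not halt, that $\nu_1,\dots,\nu_n$
are patches, and that the names $\nu_t(e)$ take at least $3n/4$ distinct
values. Then fewer than half of the pairs $(t,u)\in[n]\times\Sigma^r$ satisfy
\begin{equation} \label{eq:fit}
  \vw_J(\nu_t,u)=\vw_J(\nu_{t'},e)\quad\text{for some }t'\in[n].
\end{equation}
\end{lem}

From now on $r$, $J$, and $\rho$ are those of Lemma \ref{lem:patch}.

\subsection{Good Entries}

All random variables in this paper take finitely many values. Write
$\iota(A|W)=-\log p(A|W)$. For a parameter $d$, we say that $A$ is
\emph{light given $W$} on the event $\iota(A|W)\geq3d$. When there is no
conditioning we just say \emph{light}. Given $W$, fewer than $2^{3d}$ values
of $A$ are not light.

\begin{lem} \label{lem:matrix}
Let $\ell$ and $d\geq\log\ell+3$ be positive integers, and let
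$g=d+\lceil\log\ell\rceil+1$. Let $\mathcal{A}$ and
$\mathcal{B}=\mathcal{B}_0\times\{0,1\}^g$ be nonempty sets with
$|\mathcal{A}||\mathcal{B}|\leq2^\ell$. One can compute
$G\subseteq\mathcal{A}\times\mathcal{B}$ with the following properties.

(1) For every $a\in\mathcal{A}$ and $b_0\in\mathcal{B}_0$ there is a
$z\in\{0,1\}^g$ with $(a,(b_0,z))\in G$.

(2) If $A$ and $B$ are independent, then
$\Pr\{A,B\text{ are light and }(A,B)\in G\}\leq24\cdot2^{-d}$.

(3) If $(A,B)\in G$ and $(\tilde A,\tilde B)\in G$ with probability one, then
\begin{equation*}
  I(A,\tilde A;B,\tilde B)\geq d\Pr\{A,B\text{ are light}\}
  +d\Pr\{A,\tilde A,B,\tilde B\text{ are light and }A\neq\tilde A\}-6.
\end{equation*}
\end{lem}

Property (3) says that a good entry with both coordinates light costs $d$
bits of dependence, and that two different entries cost $2d$ bits. We can
apply it to each value of a conditioning variable $W$. With
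$(\tilde A,\tilde B)=(A,B)$ this gives
\begin{equation} \label{eq:price}
  I(A;B|W)\geq d\Pr\{A,B\text{ are light given }W\}-6.
\end{equation}

\subsection{Channel Definition}

Let $\eta\leq1/4$ be the reciprocal of an integer. It is an absolute
constant, chosen in Proposition \ref{prop:outer}. Put $P=2|\Sigma|^r$ and
$\chi=|\Gamma_{2\rho}|$, and for an integer $m\geq2$ put
\begin{equation*}
  d=\frac{3}{\eta}\lceil\log m\rceil,\qquad d'=Pd,\qquad
  g=d+\lceil2\log m\rceil+1,\qquad g'=d'+\lceil2\log m\rceil+1.
\end{equation*}
The set of names is $\mathcal{N}=[\chi]\times\{0,1\}^{Pm}$. We call the two
parts of a name its \emph{color} and its \emph{string}. Apply Lemma
\ref{lem:matrix} twice with $\ell=m^2$, once with $d$ and once with $d'$, to
obtain
\begin{align*}
  G&\subseteq\big(\mathcal{N}^{\Gamma_J}\times\{0,1\}^{2m}\big)
     \times\big(\{0,1\}^{2m}\times\{0,1\}^{g}\big),\\
  G'&\subseteq\mathcal{N}\times
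     \big((\{0,1\}^{Pm})^{\Gamma_\rho}\times\{0,1\}^{g'}\big).
\end{align*}
We take $m$ large enough that the size conditions of the lemma hold and
\begin{equation} \label{eq:large}
  \chi\leq\eta d,\qquad \chi^2d\leq\eta^2m.
\end{equation}
All these conditions hold for $m\geq m_0$, where $m_0$ is computable.

A \emph{slot} is a pair $(u,i)\in\Sigma^r\times\{0,1\}$, and $i$ is its
\emph{type}. There are $P$ slots. We number the two halves of a $2m$-bit
string 0 and 1.

\textbf{Inputs.} An input symbol of encoder 1 consists of a patch
$\nu:\Gamma_\rho\to\mathcal{N}$ and a string $\alpha_{u,i}\in\{0,1\}^{2m}$
for each slot. An input symbol of encoder 2 consists of a function
$\nu':\Gamma_{2\rho}\to\{0,1\}^{Pm}$, strings $\beta_{u,i}\in\{0,1\}^{2m}$
and $z_{u,i}\in\{0,1\}^g$ for each slot, and a string $z'_w\in\{0,1\}^{g'}$
for each $w\in\Gamma_\rho$. These determine the \emph{labels}
\begin{align*}
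  A_{u,0}&=\big(\vw_J(\nu,e),\alpha_{u,0}\big), &
  B_{u,i}&=(\beta_{u,i},z_{u,i}),\\
  A_{u,1}&=\big(\vw_J(\nu,u),\alpha_{u,1}\big), &
  B'_w&=\big(\vw_\rho(\nu',w),z'_w\big).
\end{align*}
Note that every $B'_w$ contains $\nu'(e)$.

\textbf{Output.} An input pair is \emph{good} if $(A_{u,i},B_{u,i})\in G$ for
every slot and $(\nu(w),B'_w)\in G'$ for every $w\in\Gamma_\rho$. If the pair
is not good, the output is an erasure symbol. Otherwise the output lists
\begin{itemize}
\item the string $O$ of the name $\nu(e)$, and $O'=\nu'(e)$;
\item for each slot, half $i$ of $\alpha_{u,i}$, denoted $Q_{u,i}$, and half
$i$ of $\beta_{u,i}$, denoted $Q'_{u,i}$.
\end{itemize}

Finally, set
\begin{equation*}
  C=C_m=2Pm,\qquad \delta=\delta_m=\tfrac12Pg+g'.
\end{equation*}
An unerased output has $2C$ bits. Since $g\leq(1+\eta)d$ and
$g'\leq(1+\eta)d'$,
\begin{equation} \label{eq:delta}
  \tfrac32Pd\leq\delta\leq\tfrac32(1+\eta)Pd\leq\eta^2C.
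\end{equation}
In particular $\log m\leq\delta\leq(12P/\eta)\log m$.

It may happen that no patch with names in $\mathcal{N}$ exists. The algorithm
can check this. By Section \ref{sec:inner}, $\TM$ then does not halt, and the
algorithm outputs the channel $Y=X_2\in\{0,1\}^C$, which satisfies
(\ref{eq:mainie}) and (\ref{eq:mainno}). From now on we assume that a patch
exists. By Lemma \ref{lem:matrix}(1), so does a good input pair.

\section{Inner and Outer Bounds for the IE Sum-Capacity} \label{sec:IE}

For the inner bound, fix the input of encoder 1. Encoder 2 chooses $O'$ and
all the $Q'_{u,i}$ freely, and uses Lemma \ref{lem:matrix}(1) to choose
$z_{u,i}$ and $z'_w$ so that the input pair is good. This sends $C$ bits per
channel use without error.

For the outer bound, we bound $H(Y)$ under independent inputs and use
(\ref{eq:ie}). Split $Y$ into the $P$ components $(Q_{u,i},Q'_{u,i})$ and the
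component $(O,O')$, each replaced by a null symbol under an erasure. To
describe a slot component, use two bits to name one of four cases: erasure,
$A_{u,i}$ not light, $B_{u,i}$ not light, or none of these. The second and
third cases need $3d+m$ more bits. The last case needs $2m$ more bits, and by
Lemma \ref{lem:matrix}(2) it has probability at most $24\cdot2^{-d}\leq1/(2m)$.
So the component has entropy at most $m+3d+3$. The same argument for
$(\nu(e),B'_e)$ and $G'$ bounds the entropy of the last component by
$Pm+3d'+3$. Hence
\begin{equation*}
  \CIE\leq C+6Pd+3P+3\leq C+5\delta.
\end{equation*}

\section{Inner Bound for the CF Sum-Capacity} \label{sec:inner}

Suppose $\TM$ halts. Take an action of $\mathbb{F}$ on $[n]$ in which every
point passes. Color the points greedily with $\chi$ colors so that $x$ and
$wx$ have different colors whenever $w\in\Gamma_{2\rho}$ and $wx\neq x$. We
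give a zero-error code of blocklength $n$.

The message of encoder 1 consists of strings $o_x\in\{0,1\}^{Pm}$ and
$\alpha^u_x\in\{0,1\}^{2m}$, for $x\in[n]$ and $u\in\Sigma^r$. The message of
encoder 2 consists of strings $o'_x$ and $\beta^u_x$ of the same lengths.
Each message has $nC$ bits. The CF sends strings $z^u_x\in\{0,1\}^g$ and
$z'_x\in\{0,1\}^{g'}$, which is $n\delta$ bits in all. At time $t$ the
encoders send
\begin{align*}
  \nu(w)&=(\text{color of }wt,\;o_{wt}), & \alpha_{u,0}&=\alpha^u_t, &
    \alpha_{u,1}&=\alpha^u_{ut},\\
  \nu'(w)&=o'_{wt}, & (\beta_{u,0},z_{u,0})&=(\beta^u_t,z^u_t), &
    (\beta_{u,1},z_{u,1})&=(\beta^u_{ut},z^u_{ut}),
\end{align*}
and encoder 2 places the string $z'_{wt}$ in its field $z'_w$. By the choice
of colors, $\nu(w)=\nu(w')$ exactly when $wt=w't$. So $\nu$ is a patch.

The labels of slot $(u,1)$ at time $t$ equal those of slot $(u,0)$ at time
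$ut$. Likewise, the pair $(\nu(w),B'_w)$ at time $t$ equals the pair
$(\nu(e),B'_e)$ at time $wt$. There is thus one constraint for each $z^u_x$
and one for each $z'_x$, and each involves only that string from the CF. By
Lemma \ref{lem:matrix}(1), the CF can satisfy all of them, so no output is
erased.

The receiver reads $o_x$, $o'_x$, and half 0 of $\alpha^u_x$ and $\beta^u_x$
at time $x$. It reads half 1 of $\alpha^u_x$ and $\beta^u_x$ at time
$u^{-1}x$. It therefore recovers both messages. Repeating the code proves
(\ref{eq:mainyes}). Note that encoder 1 does not use the output of the CF.

\section{Outer Bound for the CF Sum-Capacity} \label{sec:outer}

The outer bound rests on the following statement about dependent inputs.

\begin{prop} \label{prop:outer}
If $\eta$ is smaller than a certain absolute constant, the following holds
for every non-halting $\TM$, every $m\geq m_0$, and every $n$. If
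$(X_1^n,X_2^n,Z)$ satisfies $I(X_1^n;X_2^n|Z)\leq(1+\eta)n\delta$, then
\begin{equation*}
  H(Y^n|Z)\leq(1-\eta)\,2Cn.
\end{equation*}
\end{prop}

We build one such $\eta$ into the algorithm. For any code for the CF model,
\begin{equation*}
  I(X_1^n;X_2^n|Z)\leq I(W_1;W_2|Z)\leq H(Z)\leq n\delta.
\end{equation*}
By Fano's inequality, the proposition, and (\ref{eq:delta}), every achievable
sum-rate is at most $(1-\eta)2C+\delta\leq(2-\eta)C$. This proves
(\ref{eq:mainno}) with $c=\eta$.

\begin{proof}[Proof of Corollary \ref{cor:diamond}]
Use the same MAC, with links of capacity $C$ to relay 1 and $C+\delta$ to
relay 2. If $\TM$ halts, the source runs the code of Section \ref{sec:inner},
acting as the CF, and achieves rate $2C$. Suppose $\TM$ does not halt and
a rate $R>2C-\eta\delta$ is achievable. By Fano's inequality, for large $n$
we have $H(X_1^n,X_2^n)\geq H(Y^n)>n(2C-\eta\delta)$. Also
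$H(X_1^n)+H(X_2^n)\leq n(2C+\delta)$. Hence
$I(X_1^n;X_2^n)\leq(1+\eta)n\delta$, contradicting Proposition
\ref{prop:outer} with constant $Z$. So the capacity is at most
$2C-\eta\delta$. (This is clear for the channel $Y=X_2$ as well.) The gap
$\eta\delta\geq\eta\log m$ is as large as we please.
\end{proof}

In the rest of the paper, $o(1)$ denotes a quantity whose absolute value is
bounded by a function of $\eta$ alone that tends to 0 with $\eta$. We write
$o(x)$ for $o(1)\cdot x$. The proof of Proposition \ref{prop:outer} uses two
lemmas. The first collects elementary facts.

\begin{lem} \label{lem:iota}
For random variables $A$, $W$, and $W'$,
\begin{align}
  \E\big(\iota(A|W,W')-\iota(A|W)\big)^+&\leq1, \label{eq:up}\\
  \E\big(\iota(A|W)-\iota(A|W,W')\big)^+&\leq1+I(A;W'|W). \label{eq:down}
\end{align}
If $Q$ is a function of $A$ that takes at most $2^a$ values given $W$, then
for every $b\geq0$,
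\begin{equation} \label{eq:list}
  H(Q|W)\leq1+b\Pr\{\iota(A|W)<b\}+a\Pr\{\iota(A|W)\geq b\}.
\end{equation}
\end{lem}

The second is the heart of the paper. It says that if $N$ good entries each
show fresh halves, and cost only $d/2$ bits of dependence apiece, then they
must be repeated in pairs.

\begin{lem} \label{lem:match}
Let $G$ be as in Lemma \ref{lem:matrix}, with $1/\eta\leq d\leq\eta^2m$. Let
$V,A_1,\dots,A_N$ be functions of $X$, and let $B_1,\dots,B_N$ be functions
of $X'$, with $(A_j,B_j)\in G$ for all $j$. Suppose each $A_j$ takes at most
$2^{2m}$ values given $V$, and each $B_j$ takes at most $2^{(2+\eta)m}$
values. Let $Q_j,Q'_j\in\{0,1\}^m$ be functions of $A_j$ and $B_j$,
respectively. Suppose that
\begin{gather*}
  H(Q^N|V)\geq(1-\eta)Nm,\qquad H(Q'^N)\geq(1-\eta)Nm,\\
  I(X;X')\leq\eta^2Nm,\qquad I(X;X'|V)\leq(\tfrac12+\eta)Nd.
\end{gather*}
Then there is a partial map $\pi$ from $[N]$ to $[N]$, depending on $(X,X')$
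and having no fixed points, such that
\begin{equation*}
  H(\pi)=o(Nm),\qquad \E\big|\{j:A_j=A_{\pi(j)}\}\big|=(1-o(1))N.
\end{equation*}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:outer}]
Suppose that $I(X_1^n;X_2^n|Z)\leq(1+\eta)n\delta$ but
$H(Y^n|Z)>(1-\eta)2Cn$. We derive a contradiction for small $\eta$.

A \emph{position} is a pair consisting of a time and a slot. There are $N=Pn$
positions, which we index by $j$. The inputs determine four lists $O^n$,
$O'^n$, $Q^N$, and $Q'^N$ of $Nm$ bits each. These lists and the set of
erased times determine $Y^n$. By (\ref{eq:large}) and (\ref{eq:delta}),
\begin{equation*}
  H(Y^n|Z)\geq(4-o(1))Nm,\qquad
  I(X_1^n;X_2^n|Z)\leq(\tfrac32+o(1))Nd=o(Nm).
\end{equation*}

\emph{Step 1: Discarding bad times.}
Let $\mathcal{F}_t=(X_1^n,Z,O'^{t-1})$. Call the time $t$ \emph{bad} if $Y_t$
is erased or $\iota(O'_t|\mathcal{F}_t)<Pm/2$, and let $\Xi$ be the set of
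bad times. The bound on $H(Y^n|Z)$ shows that the expected number of erasures
is $o(n)$, and that
\begin{equation*}
  \sum_tH(O'_t|\mathcal{F}_t)\geq H(O'^n|Z)-I(X_1^n;X_2^n|Z)\geq(1-o(1))Nm.
\end{equation*}
By (\ref{eq:list}), $\E|\Xi|=o(n)$.

Let $T_1,\dots,T_n$ be any functions of $(X_1^n,Z,\Xi)$. We claim that
\begin{equation} \label{eq:stilllight}
  \sum_t\Pr\{t\notin\Xi,\ \iota(O'_t|T_t)<3d'\}\leq\frac{12n}{Pm}.
\end{equation}
Since $3d'\leq Pm/4$, the $t$th event implies
$\iota(O'_t|\mathcal{F}_t)-\iota(O'_t|T_t)\geq Pm/4$. Insert
$\iota(O'_t|\mathcal{F}_t,\Xi)$ between the two terms, and apply
(\ref{eq:down}) and (\ref{eq:up}). The positive parts of these differences
then have total expectation at most
$2n+\sum_tI(O'_t;\Xi|\mathcal{F}_t)\leq3n$. Markov's inequality gives
(\ref{eq:stilllight}).

Now replace the inputs at every bad time by one fixed good pair. Call the
resulting input sequences $X$ and $X'$, and put $Z'=(Z,\Xi)$. From here on,
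all labels and lists refer to $X$ and $X'$, and every input pair is good.
Since $H(\Xi)\leq n$ and $\E|\Xi|=o(n)$,
\begin{align}
  H(O^n,O'^n,Q^N,Q'^N|Z')&\geq(4-o(1))Nm, \label{eq:full}\\
  I(X;X'|Z')&\leq(\tfrac32+o(1))Nd. \label{eq:budget}
\end{align}

\emph{Step 2: Dividing the dependence between $G'$ and $G$.}
Let $V=(\nu_1,\dots,\nu_n)$ be the list of patches in $X$, and define
\begin{equation*}
  v=\frac{H(V|Z')}{Nm},\qquad h=\frac{H(Q^N|V,Z')}{Nm}\leq1.
\end{equation*}
Since $V$ determines $O^n$, (\ref{eq:full}) gives $v+h\geq2-o(1)$.

Reveal the $n|\Gamma_\rho|$ names $\nu_t(w)$ one at a time. Let $\Lambda$ be
the expected number that are light, for the parameter $d'$, given $Z'$ and
the names revealed before them. Names at bad times are constant, and so are
never light. At any other time, $B'_w$ contains $O'_t$, so it is light
whenever $O'_t$ is. By the chain rule, (\ref{eq:price}) for $G'$, and
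(\ref{eq:stilllight}) applied once for each $w$,
\begin{equation*}
  I(V;X'|Z')\geq d'\Big(\Lambda-\frac{12n|\Gamma_\rho|}{Pm}\Big)
  -6n|\Gamma_\rho|=d'\Lambda-o(Nd).
\end{equation*}
By (\ref{eq:list}),
$H(V|Z')\leq\Lambda(Pm+\log\chi)+n|\Gamma_\rho|(3d'+1)$. Using
(\ref{eq:large}), we get $\Lambda\geq(1-o(1))vn-o(n)$. Since $d'n=Nd$,
(\ref{eq:budget}) shows that $v\leq2$, and so
\begin{equation} \label{eq:namecost}
  I(V;X'|Z')\geq(v-o(1))Nd.
\end{equation}

Next, reveal $A_1,\dots,A_N$ in order, conditioning on $(V,Z')$. Each takes
at most $2^{2m}$ values. By (\ref{eq:list}), the expected number that are
light given the past is at least $(h/2-o(1))N$. By (\ref{eq:full}) and
(\ref{eq:budget}), $H(Q'^N|X,Z')\geq(1-o(1))Nm$. So by (\ref{eq:list}), all
but $o(N)$ of the $B_j$, in expectation, are light given $(V,Z',A^{j-1})$.
Then (\ref{eq:price}) gives $I(X;X'|V,Z')\geq(h/2-o(1))Nd$.

Adding this to (\ref{eq:namecost}) and comparing with (\ref{eq:budget}) gives
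$v+h/2\leq3/2+o(1)$. Together with $v+h\geq2-o(1)$ and $h\leq1$, this yields
$h=1-o(1)$ and $v=1+o(1)$. Hence
\begin{equation} \label{eq:tight}
  I(X;X'|V,Z')\leq(\tfrac12+o(1))Nd.
\end{equation}

\emph{Step 3: Finding the matching.}
For each value of $Z'$, compute under the conditional distribution the
quantity $I_1=I(X;X'|V)/(Nd)$ and the nonnegative quantity
\begin{equation*}
  I_2=\frac{I(X;X')+3Nm-H(Q^N|V)-H(Q'^N)-H(O^n)}{Nm}.
\end{equation*}
We have $\E I_1\leq1/2+o(1)$ and $\E I_2\leq\epsilon$ for some positive
$\epsilon=o(1)$. Fix a value of $Z'$ at which $I_1+I_2/\sqrt\epsilon$ is at
most its mean, and condition on it from now on. Then $I_1\leq1/2+o(1)$ and
$I_2=o(1)$. So Lemma \ref{lem:match} applies, with $\eta$ replaced by a
larger quantity that is still $o(1)$. Let $\pi$ be the resulting map.

Call $j$ \emph{matched} if $A_j=A_{\pi(j)}$. Let $\Pi$ record $\pi$, the set
of matched positions, and, for each $t$, the partition of $\Gamma_\rho$ into
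level sets of $\nu_t$. By (\ref{eq:large}), $H(\Pi)=o(Nm)$.

Suppose $q$ matched positions $j$ have the same type as $\pi(j)$. For each of
them $Q_j=Q_{\pi(j)}$. The edges $\{j,\pi(j)\}$ for these $j$ contain a forest
with at least $q/2$ edges, so $H(Q^N|\Pi)\leq m(N-\E q/2)$. Hence
$\E q=o(N)$. It follows that all but $o(N)$ positions of type 1, in
expectation, are matched to positions of type 0. If $(t,u,1)$ is matched to
$(t',u',0)$, then
\begin{equation} \label{eq:glue}
  \nu_t(vu)=\nu_{t'}(v)\quad\text{for all }v\in\Gamma_J.
\end{equation}

\emph{Step 4: Gluing the patches.}
On $[n]\times\Gamma_\rho$, take the equivalence relation generated by two
rules. First, $(t,w)\sim(t,w')$ if $\nu_t(w)=\nu_t(w')$. Second,
$(t,vu)\sim(t',v)$ for all $v\in\Gamma_J$ if $(t,u,1)$ is matched to a
position of type 0 at time $t'$. This relation is determined by $\Pi$, and by
(\ref{eq:glue}) equivalent points carry equal names. Let $q'$ be the number
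of classes that contain a point $(t,e)$. Then
\begin{equation*}
  (1-o(1))Nm\leq H(O^n)\leq H(\Pi)+Pm\,\E q',
\end{equation*}
so $\E q'=(1-o(1))n$.

For small $\eta$, there is therefore an outcome in which $q'\geq3n/4$ and at
least half of the positions of type 1 are matched to positions of type 0. In
this outcome, replace each name $\nu_t(w)$ by the equivalence class of
$(t,w)$. This preserves the level sets of each $\nu_t$, so the new functions
are patches. They have $q'$ distinct names at $e$, and (\ref{eq:fit}) holds
for at least half of the pairs $(t,u)$. This contradicts Lemma
\ref{lem:patch}.
\end{proof}

\section{Conclusion}

The sum-capacity of a two-user MAC with a cooperation facilitator cannot be
approximated to within a fixed constant factor by any algorithm. The
difficulty already appears for deterministic channels and logarithmic
cooperation rates, the regime in which \cite{NELH} found large gains. Its
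source is that one act of cooperation can be reused at several times, and the
best pattern of reuse is uncomputable.

The result has limits. We have not estimated $c$, and the value given by the
proof is small. The alphabets grow with the machine, so we do not exhibit one
fixed channel whose capacity is an uncomputable number. We also do not settle
whether an edge of vanishing capacity can change the capacity region of a
fixed network of noiseless links \cite{LE}.

\appendices

\section{Proof of Lemma \ref{lem:patch}}

Let $\gamma=\lambda/(|\Gamma_{r_0}||\Sigma|)$, where we may assume
$\lambda\leq1$. Choose $r$ with $(1-\gamma^2)^{r/2}\leq1/10$, and let
$J=20(r+1)|\Gamma_{r+r_0}|$. The plan is to build a graph from the views,
show that it expands, and conclude that a random walk rarely returns to the
central views.

\emph{The graph.}
Let $\Omega=[n]\times\Gamma_{r+r_0}$. For $j\leq J$, let $n_j$ be the number
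of distinct views $\vw_j(\nu_t,w)$ with $(t,w)\in\Omega$. The $n_j$ are
nondecreasing and at most $|\Omega|$. So we may fix $j<J$ with
\begin{equation*}
  n_{j+1}-n_j\leq\frac{n}{20(r+1)}.
\end{equation*}
Call a $j$-view \emph{split} if it is the restriction of two different
$(j+1)$-views occurring in $\Omega$. At most $2(n_{j+1}-n_j)$ of those
$(j+1)$-views restrict to split views.

Let $\mathcal{V}$ be the set of unsplit $j$-views that occur at some $(t,w)$
with $w\in\Gamma_r$. For $x\in\mathcal{V}$ and $s\in\Sigma$, put
$s\cdot x=\vw_j(\nu_t,sw)$, where $(t,w)\in\Omega$ is any occurrence of $x$.
This does not depend on the occurrence, because it is determined by the
$(j+1)$-view at $w$. If $x,y\in\mathcal{V}$ and $y=s\cdot x$, then
$x=s^{-1}\cdot y$. To see this, use an occurrence of $x$ with
$w\in\Gamma_r$, so that $(t,sw)\in\Omega$ is an occurrence of $y$.

\emph{Expansion.}
For nonempty $\Phi\subseteq\mathcal{V}$, let $\partial\Phi$ be the set of
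pairs $(x,s)\in\Phi\times\Sigma$ with $s\cdot x\notin\Phi$. For each
generator $s$, the map $x\mapsto s\cdot x$ is a partial injection of $\Phi$.
Extend it to a permutation. This defines an action of $\mathbb{F}$ on $\Phi$
in which $sx=s\cdot x$ whenever $(x,s)\notin\partial\Phi$.

Let $x\in\Phi$ occur at $(t,w)$ with $w\in\Gamma_r$. Suppose that
$(vx,s)\notin\partial\Phi$ for all $v\in\Gamma_{r_0}$ and $s\in\Sigma$. By
induction on length, $kx=\vw_j(\nu_t,kw)$ for all $k\in\Gamma_{r_0}$. By
(P1), this equals $x$ exactly when $\nu_t(kw)=\nu_t(w)$. By (P2), $x$ passes.
Hence at most $|\Gamma_{r_0}||\partial\Phi|$ points fail, and Theorem
\ref{thm:bclv} gives
\begin{equation} \label{eq:iso}
  |\partial\Phi|\geq\gamma|\Sigma||\Phi|.
\end{equation}

Let $\mathbf{M}$ be the symmetric matrix on $\mathcal{V}$ with entries
$|\{s:s\cdot x=y\}|/|\Sigma|$. Then $\|\mathbf{M}\|\leq\sqrt{1-\gamma^2}$, by
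the usual proof of Cheeger's inequality \cite{Dodziuk}, which we recall. Let
$\varphi\geq0$ be a unit vector on $\mathcal{V}$, extended by zero. Give the
pair $(x,s)\in\mathcal{V}\times\Sigma$ weight $\omega=1/(2|\Sigma|)$ if
$s\cdot x\in\mathcal{V}$, and weight $\omega=1/|\Sigma|$ otherwise. Then
\begin{equation*}
  \sum_{x,s}\omega\,\big(\varphi(x)\pm\varphi(s\cdot x)\big)^2
  =1\pm\langle\varphi,\mathbf{M}\varphi\rangle.
\end{equation*}
Integrating (\ref{eq:iso}) over the level sets of $\varphi^2$ gives
$\sum\omega|\varphi(x)^2-\varphi(s\cdot x)^2|\geq\gamma$. By the
Cauchy--Schwarz inequality,
$\gamma^2\leq1-\langle\varphi,\mathbf{M}\varphi\rangle^2$. Since $\mathbf{M}$
is nonnegative, its norm is attained at such a $\varphi$.

\emph{The walk.}
Choose $T\subseteq[n]$ containing one $t$ for each distinct central view
$\vw_j(\nu_t,e)$. Then $|T|\geq3n/4$. For $u=s_r\cdots s_1$ and $t\in T$,
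consider the views $x_i=\vw_j(\nu_t,s_i\cdots s_1)$, $0\leq i\leq r$.

Fix $u$ and $i$, and consider those $t\in T$ for which $x_0,\dots,x_{i-1}$
are unsplit. They have distinct $(j+1)$-views at $s_i\cdots s_1$. For $i=0$
this is clear. For $i\geq1$, that view determines $x_{i-1}$, which in turn
determines $x_{i-2},\dots,x_0$. Hence at most $2(n_{j+1}-n_j)$ of them have
$x_i$ split. So for each $u$, at most $n/10$ elements of $T$ ever meet a
split view.

The other walks stay in $\mathcal{V}$ and satisfy $x_i=s_i\cdot x_{i-1}$.
If (\ref{eq:fit}) holds, then $x_r$ is central. Let $\mathcal{C}$ be the set
of central views in $\mathcal{V}$. Averaged over $u$, the number of these
walks that end in $\mathcal{C}$ is at most
$\langle\one_{\mathcal{C}},\mathbf{M}^r\one_{\mathcal{C}}\rangle\leq n/10$.
Therefore the fraction of pairs $(t,u)$ satisfying (\ref{eq:fit}) is at most
$\frac14+\frac1{10}+\frac1{10}<\frac12$. \hfill$\square$

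\section{Proof of Lemma \ref{lem:matrix}}

Let $s=\ell4^d$. For $q\in\{1,2\}$, a \emph{$q$-configuration} consists of at
most $s$ tuples from $\mathcal{A}^q$, all of whose entries are distinct, and
at most $s$ tuples from $\mathcal{B}^q$, which are distinct in each
coordinate. A \emph{hit} is a pair consisting of one tuple of each kind that
lies in $G$ in every coordinate. We require property (1) and

($*$) every $q$-configuration has fewer than $6s^22^{-qd}$ hits.

\noindent Both conditions can be checked in finite time. So it suffices to
show that a suitable $G$ exists and that ($*$) implies (2) and (3).

Put each pair in $G$ independently with probability $2^{-d}$. Property (1)
fails with probability at most
$2^\ell(1-2^{-d})^{2^g}\leq2^\ell e^{-2\ell}<1/2$. In a fixed configuration,
the entries of $\mathcal{A}\times\mathcal{B}$ involved in the possible hits
are all distinct. So the number of hits is binomial, with mean at most
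$s^22^{-qd}$. A binomial variable with mean at most $t/6$ reaches $t$ with
probability at most $2^{-t}$ \cite[Thm.~4.4]{MU}, and here
$t=6s^22^{-qd}\geq6\ell s$. There are at most $2^{4\ell s}$ configurations
for each $q$. So ($*$) fails with probability at most $2^{1-2\ell s}<1/2$,
and $G$ exists.

Let $(A,\tilde A)$ be independent of $(B,\tilde B)$. Let $p_2$ be the
probability that all four are light, $A\neq\tilde A$, and
$(A,B),(\tilde A,\tilde B)\in G$. Draw $s$ independent samples of each of the
two pairs. On each side, keep a sample if its two entries are light and it
shares no value with another sample whose entries are light. On the
$\mathcal{A}$ side, also require its two entries to differ. The kept samples
form a 2-configuration. Given the values of a sample, the probability that it
shares one with another light sample is at most $4s2^{-3d}\leq1/2$. So the
expected number of hits is at least $s^2p_2/4$, and ($*$) gives
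$p_2\leq24\cdot2^{-2d}$. The same argument with $q=1$ proves (2).

For (3), let $\mu$ be the joint law, and let $\mu'$ be the product of the
laws of $(A,\tilde A)$ and $(B,\tilde B)$. Let $\mathcal{S}$ be the event
that both pairs lie in $G$. Let $\varphi$ be $d$ times the sum of the
indicators of the two events in (3). The bounds just proved give
$\E_{\mu'}[2^\varphi\one_{\mathcal{S}}]\leq1+24+24<2^6$. Since
$\mu(\mathcal{S})=1$, Jensen's inequality gives
\begin{equation*}
  I(A,\tilde A;B,\tilde B)=D(\mu\|\mu')
  \geq\E_\mu\varphi-\log\E_{\mu'}[2^\varphi\one_{\mathcal{S}}]
  \geq\E_\mu\varphi-6. \tag*{$\square$}
\end{equation*}

\section{Proof of Lemma \ref{lem:iota}}

The ratio $p(A|W)/p(A|W,W')$ has mean at most 1, and $(\log x)^+\leq x$. This
gives (\ref{eq:up}). The difference $\iota(A|W)-\iota(A|W,W')$ has mean
$I(A;W'|W)$, so (\ref{eq:down}) follows from (\ref{eq:up}). For
(\ref{eq:list}), use one bit to say whether $\iota(A|W)<b$. If so, $A$ lies
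in a list of at most $2^b$ values determined by $W$. \hfill$\square$

\section{Proof of Lemma \ref{lem:match}}

Put $L=\eta m$, so that $1/L$, $d/L$, and $L/m$ are all $o(1)$. For
$S\subseteq[N]$, define
\begin{equation*}
  f_j(S)=\Big(1-\frac{\iota(A_j|A_{S\setminus\{j\}},V)}{L}\Big)^+,\qquad
  f'_j(S)=\Big(1-\frac{\iota(B_j|B_{S\setminus\{j\}})}{L}\Big)^+.
\end{equation*}
These lie in $[0,1]$ and measure how nearly the other labels in $S$ determine
label $j$. The first depends only on $X$, the second only on $X'$, and
neither depends on whether $j\in S$. If $f_j(S)>0$, then $A_j$ lies in a list
of at most $2^L$ values determined by $(A_S,V)$. By (\ref{eq:up}),
\begin{equation} \label{eq:mono}
  \E\big(f_j(S)-f_j(T)\big)^+\leq1/L\qquad\text{for }S\subseteq T,
\end{equation}
and the same holds for $f'_j$.

Below, $j$ is uniform on $[N]$, and $S_\theta$ contains each position
independently with probability $\theta$. These choices are independent of
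$(X,X')$. Entropies are computed for fixed sets and then averaged. Error
terms may depend on fixed parameters such as $\theta$. We will show that
$f_j(S)$ and $f'_j(S)$ both behave like $\one\{\pi(j)\in S\}$.

\subsection*{Step 1: Labels cannot become determined too quickly}

Define
\begin{equation*}
  p(\theta)=\E f_j(S_\theta),\qquad \bar p(\theta)=\int_0^\theta p(u)\,du,
  \qquad h(\theta)=\frac{\E H(A_{S_\theta}|V)}{2Nm}.
\end{equation*}
By (\ref{eq:list}),
$H(A_j|A_{S\setminus\{j\}},V)\leq1+L+2m(1-\E f_j(S))$ for fixed $j$ and $S$.
The chain rule, applied in a uniformly random order, gives
\begin{equation} \label{eq:hup}
  h(\theta)\leq\theta-\bar p(\theta)+o(1).
\end{equation}

Let $D(S)=S\cup\{j:f_j(S)>0\}$. For any sets $S$ and $T$, we claim that
\begin{equation} \label{eq:supply}
  m\,\E|D(S)\cap D(T)|\leq I(A_S;A_T|V)+o(Nm).
\end{equation}
Let $K$ record the set $D(S)\cap D(T)$ and the $Q_j$ on it. The hypothesis on
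$H(Q^N|V)$ gives $H(K|V)\geq m\E|D(S)\cap D(T)|-\eta Nm$. Both $H(K|A_S,V)$
and $H(K|A_T,V)$ are at most $N+NL$. The claim now follows from
\begin{equation*}
  H(K|V)\leq I(A_S;A_T|V)+H(K|A_S,V)+H(K|A_T,V).
\end{equation*}
Taking $T=S=S_\theta$ in (\ref{eq:supply}) gives
\begin{equation} \label{eq:hlow}
  h(\theta)\geq\tfrac12\big(\theta+(1-\theta)p(\theta)\big)-o(1).
\end{equation}

By (\ref{eq:hup}) and (\ref{eq:hlow}),
$(1-\theta)p(\theta)+2\bar p(\theta)\leq\theta+o(1)$, uniformly in $\theta$.
After division by $(1-\theta)^3$, the left side is the derivative of
$\bar p(\theta)/(1-\theta)^2$. Integrating gives
\begin{equation} \label{eq:pbar}
  \bar p(\theta)\leq\theta^2/2+o(1).
\end{equation}
Define $p'$ and $\bar p'$ from $f'_j$ in the same way. The same argument
gives (\ref{eq:pbar}) for $\bar p'$.

\subsection*{Step 2: Revealing labels on both sides}

Fix $x\in(0,1)$. Give each position an independent uniform time in $[0,1]$.
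At that time, reveal its $A$-label with probability $x$, and its $B$-label
otherwise. If position $j$ has time $u$, then what is known just before it is
$W=(V,A_S,B_T)$, where $S$ and $T$ are disjoint random subsets of
$[N]\setminus\{j\}$ with densities $xu$ and $(1-x)u$. By the chain rule,
revealing either $A_j$ or $B_j$ lowers $I(X;X'|W)$ by at least
$I(A_j;B_j|W)$. So (\ref{eq:price}) and the hypothesis on $I(X;X'|V)$ give
\begin{equation} \label{eq:bothlight}
  \int_0^1\Pr\{A_j,B_j\text{ are light given }W\}\,du\leq\tfrac12+o(1).
\end{equation}

Put
\begin{equation*}
  \Delta=\big(\iota(A_j|A_S,V)-\iota(A_j|W)\big)^+,\qquad
  \Delta'=\big(\iota(B_j|B_T)-\iota(B_j|W)\big)^+.
\end{equation*}
If $A_j$ is not light given $W$, then $1-f_j(S)\leq(3d+\Delta)/L$, and
similarly for $B_j$. So the indicator of the event in (\ref{eq:bothlight}) is
at least
\begin{equation*}
  (1-f_j(S))(1-f'_j(T))-(6d+\Delta+\Delta')/L.
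\end{equation*}
By (\ref{eq:down}) and the chain rule in random order,
\begin{equation*}
  \int_0^1\E\Delta\,du\leq1+\int_0^1\E I(A_j;X'|A_S,V)\,du
  \leq1+\frac{I(X;X')}{xN}=o(L).
\end{equation*}
Similarly, $\int\E\Delta'\,du\leq1+I(X;X')/((1-x)N)=o(L)$. Substituting into
(\ref{eq:bothlight}) and expanding,
\begin{equation*}
  \tfrac12+\int_0^1\E f_j(S)f'_j(T)\,du
  \leq\frac{\bar p(x)}{x}+\frac{\bar p'(1-x)}{1-x}+o(1).
\end{equation*}
By (\ref{eq:pbar}), the right side is at most $1/2+o(1)$. So (\ref{eq:pbar})
holds with equality for both $\bar p$ and $\bar p'$, at every fixed point of
$(0,1)$, and
\begin{equation} \label{eq:notboth}
  \int_0^1\E f_j(S)f'_j(T)\,du=o(1).
\end{equation}

By (\ref{eq:mono}), $p$ and $p'$ are nondecreasing up to an error of $1/L$.
Taking difference quotients of $\bar p$ and $\bar p'$, and then using
(\ref{eq:hup}) and (\ref{eq:hlow}), we get for each fixed $\theta\in(0,1)$
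\begin{equation} \label{eq:curve}
  p(\theta)=\theta+o(1),\qquad p'(\theta)=\theta+o(1),\qquad
  h(\theta)=\theta-\theta^2/2+o(1).
\end{equation}

Now take $x=1/2$. Couple the sets so that $S\subseteq S_{1/2}$ and
$T\subseteq S_{1/2}^c$. Fix $\epsilon\in(0,1)$ and let $u\geq1-\epsilon$. By
(\ref{eq:mono}) and (\ref{eq:curve}),
$\E|f_j(S_{1/2})-f_j(S)|\leq\epsilon/2+o(1)$, and likewise for $f'_j$. Then
(\ref{eq:notboth}) gives $\E f_j(S_{1/2})f'_j(S_{1/2}^c)\leq\epsilon+o(1)$.
As $\epsilon$ is arbitrary, this mean is $o(1)$. Both factors have mean
$1/2+o(1)$, so the product of their complements also has mean $o(1)$. The
identity $a+b-1=ab-(1-a)(1-b)$ now gives
\begin{equation} \label{eq:compl}
  \E\big|f_j(S_{1/2})+f'_j(S_{1/2}^c)-1\big|=o(1).
\end{equation}

\subsection*{Step 3: Exactly one of four parts determines each label}

Split $[N]$ uniformly at random into four parts $T_1,\dots,T_4$, and write
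$\phi_a=f_j(T_a)$. By (\ref{eq:curve}),
\begin{equation*}
  \E I(A_{T_1};A_{T_2}|V)=2Nm\big(2h(\tfrac14)-h(\tfrac12)\big)
  =(\tfrac18+o(1))Nm.
\end{equation*}
Distinguishing whether $j$ lies in $T_1$, in $T_2$, or in neither,
\begin{equation*}
  \frac{\E|D(T_1)\cap D(T_2)|}{N}\geq2\cdot\tfrac14\,p(\tfrac14)
  +\tfrac12\E\phi_1\phi_2.
\end{equation*}
So (\ref{eq:supply}) gives $\E\phi_1\phi_2=o(1)$. By symmetry the same holds
for every two parts. Hence all but the largest $\phi_a$ are $o(1)$ in mean.
Since $\sum_a\E\phi_a=1+o(1)$, the largest has mean $1-o(1)$. Thus

(i) $(\phi_1,\dots,\phi_4)$ is within $o(1)$ in mean of a standard basis
vector.

\noindent For $a\neq b$, (\ref{eq:mono}) and (i) show that
$(\phi_a+\phi_b-f_j(T_a\cup T_b))^+$ has mean $o(1)$. By (\ref{eq:curve}),
the difference itself has mean $o(1)$. Thus

(ii) $\E|f_j(T_a\cup T_b)-\phi_a-\phi_b|=o(1)$.

\subsection*{Step 4: The partner of a position}

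By Markov's inequality, outside a set of pairs $(j,X)$ of probability $o(1)$,
statements (i) and (ii) hold with the mean taken over the partition alone.
Fix such a pair. Identify $S\subseteq[N]\setminus\{j\}$ with the sign vector
$\xi$ that equals $+1$ exactly on $S$. Define
\begin{equation*}
  F(\xi)=f_j(S)-f_j(S^c)\in[-1,1],\qquad
  \hat F(U)=\E F(\xi)\xi^U,\qquad \xi^U=\prod_{i\in U}\xi_i.
\end{equation*}

Two independent uniform vectors $\xi$ and $\xi'$ define a uniform partition,
in which $T_1,T_2,T_3,T_4$ correspond to the sign pairs $++$, $+-$, $-+$,
$--$. By (ii), up to errors that are $o(1)$ in mean,
\begin{align*}
  F(\xi)&=\phi_1+\phi_2-\phi_3-\phi_4,\\
  F(\xi')&=\phi_1-\phi_2+\phi_3-\phi_4,\\
  F(\xi\xi')&=\phi_1-\phi_2-\phi_3+\phi_4.
\end{align*}
The product of the right sides equals 1 at every standard basis vector. By
(i),
\begin{equation*}
  \sum_U\hat F(U)^3=\E F(\xi)F(\xi')F(\xi\xi')=1-o(1).
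\end{equation*}
Since $\sum_U\hat F(U)^2\leq1$, some $U$ has $\hat F(U)=1-o(1)$.

This $U$ is a singleton. It is not empty, because $F$ is odd. Given $T_a$,
the coordinates of $\xi$ are independent, with mean $\pm1$ on $T_a$ and
$\mp1/3$ off it. So $\E[\xi^U|T_a]$ has second moment
$(\frac14+\frac34\cdot\frac19)^{|U|}=3^{-|U|}$. As $\phi_a$ depends only on
$T_a$, and $\sum_a\E\phi_a^2=1+o(1)$, the Cauchy--Schwarz inequality gives
\begin{equation*}
  |\hat F(U)|\leq3^{-|U|/2}\sum_a(\E\phi_a^2)^{1/2}+o(1)
  \leq2\cdot3^{-|U|/2}+o(1).
\end{equation*}
For $|U|\geq2$ this is at most $2/3+o(1)$. So $U=\{i\}$ for some $i\neq j$,
and $\E|F(\xi)-\xi_i|=1-\hat F(\{i\})=o(1)$.

For every $(j,X)$, let $\pi_1(j)$ be the position $i$ with
$\hat F(\{i\})>3/4$, if there is one. It is unique by Parseval's identity.
Define $\pi_2(j)$ in the same way from $F'(\xi)=f'_j(S)-f'_j(S^c)$. By
(\ref{eq:compl}), $\E|F-F'|=o(1)$. So with probability $1-o(1)$, both
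$\pi_1(j)$ and $\pi_2(j)$ are defined and they are equal. Let $\mathcal{E}$
be the set of $j$ for which this happens, and let $\pi$ be the common
restriction to $\mathcal{E}$. Since
$|f_j(S)-\one\{i\in S\}|\leq|F(\xi)-\xi_i|$,
\begin{equation} \label{eq:dict}
  \E\big|f_j(S_{1/2})-\one\{\pi(j)\in S_{1/2}\}\big|=o(1).
\end{equation}

Given $\mathcal{E}$, the map $\pi$ is a function of $X$ and also a function
of $X'$. Therefore
\begin{equation*}
  H(\pi)\leq H(\mathcal{E})+I(X;X'|\mathcal{E})\leq2N+I(X;X')=o(Nm).
\end{equation*}

\subsection*{Step 5: Most positions form isolated pairs}

Fix $\tau\in(0,1/2)$, and couple $S_\tau\subseteq S_{1/2}$. Given $S_\tau$, a
position outside it lies outside $S_{1/2}$ with probability at least $1/2$.
By (\ref{eq:mono}) and (\ref{eq:dict}),
\begin{equation*}
  \E f_j(S_\tau)\one\{\pi(j)\notin S_\tau\}
  \leq2\E f_j(S_{1/2})\one\{\pi(j)\notin S_{1/2}\}+o(1)=o(1).
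\end{equation*}
Since $p(\tau)=\tau+o(1)$, it follows that
$\E f_j(S_\tau\cup\{\pi(j)\})=1-o(1)$. This holds for every fixed $\tau$, so
it also holds for some $\tau$ that tends to 0 slowly with $\eta$. By Markov's
inequality, there is a fixed set $S_*$ of size $o(N)$ such that
\begin{equation*}
  j\in\mathcal{E}\quad\text{and}\quad f_j(S_*\cup\{\pi(j)\})>0
\end{equation*}
with probability $1-o(1)$. Call such positions \emph{linked}.

Let $W_*$ consist of $V$, $A_{S_*}$, $\pi$, and the set of linked positions.
It contains $(V,\mathcal{E})$ and is a function of $(X,\mathcal{E})$. Hence
\begin{equation} \label{eq:left}
  I(X;X'|W_*)\leq I(X;X'|V)+N\leq(\tfrac12+o(1))Nd.
\end{equation}
Also $H(W_*|V)=o(Nm)$, so $H(Q^N|W_*)\geq(1-o(1))Nm$.

Draw an arc from each linked $j$ to $\pi(j)$. This graph is determined by
$W_*$. Given $W_*$ and $A_{\pi(j)}$, the label of a linked position $j$ takes
at most $2^L$ values. All out-degrees are at most one, so each weakly
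connected component has a vertex that is reachable from all its other
vertices. Given $W_*$, the $A$-labels of a component with $k$ vertices
therefore take at most $2^{2m+(k-1)L}$ values. For $k\geq3$, this exponent
falls short of $km$ by at least $k(m/3-L)$. The bound on $H(Q^N|W_*)$ then
shows that, in expectation, only $o(N)$ positions lie in components with
three or more vertices. Isolated positions are not linked. So all but $o(N)$
positions, in expectation, lie in components with two vertices. We call these
components \emph{pairs}.

\subsection*{Step 6: The two labels of a pair are equal}

Given $W_*$, list the pairs in a fixed order, and let $n'$ be their number.
Thus $\E n'=(1/2-o(1))N$. Let $\hat A_k$, $\hat B_k$, and $\hat Q_k$ denote
the two $A$-labels, the two $B$-labels, and the two strings $Q_j$ of pair $k$.
Sums over $k$ are taken for a fixed value of $W_*$ and then averaged. Put
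$H_0=H(\hat Q^{n'}|W_*)$, so that $H_0\geq(1-o(1))Nm$.

Given $W_*$, each $\hat A_k$ takes at most $2^{2m+L}$ values. Hence
$H(\hat A_k|\hat Q_k,W_*)\leq2m+L-H(\hat Q_k|W_*)$, and
\begin{align*}
  \sum_kH(\hat Q_k|\hat A^{k-1},W_*)
  &\geq\sum_k\big(H(\hat A_k|\hat A^{k-1},W_*)-H(\hat A_k|\hat Q_k,W_*)\big)\\
  &\geq2H_0-(2m+L)\E n'\geq(1-o(1))Nm.
\end{align*}
By (\ref{eq:list}), for all but $o(N)$ pairs in expectation, both $A$-labels
of pair $k$ are light given $(\hat A^{k-1},W_*)$. The same is true of the
$B$-labels. Indeed, the conditioning variable is a function of
$(X,\mathcal{E})$, and
\begin{equation*}
  \sum_jH(Q'_j|X,\mathcal{E})\geq H(Q'^N)-I(X;X')-N\geq(1-o(1))Nm.
\end{equation*}

Let $n''$ be the number of pairs whose two $A$-labels differ. By the chain
rule and Lemma \ref{lem:matrix}(3),
\begin{equation*}
  I(X;X'|W_*)\geq\sum_kI(\hat A_k;\hat B_k|\hat A^{k-1},W_*)
  \geq d\,(\E n'+\E n'')-o(Nd).
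\end{equation*}
Comparing with (\ref{eq:left}) gives $\E n''=o(N)$. So with probability
$1-o(1)$, the position $j$ is linked and lies in a pair with equal
$A$-labels. In that case $A_j=A_{\pi(j)}$. \hfill$\square$

\end{document}
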